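# The $t\sqrt{\log t}$ law for self-repelling motion in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary self-repelling Brownian polymer in the plane satisfies $\mathbb E|X_t|^2\asymp t\sqrt{\log t}$ at every coupling strength, as conjectured by Tóth and Valkó. The best previous bounds were $t\log\log t$ and $t\log t$. The same law holds for the stationary Gaussian "true" self-avoiding walk on $\mathbb Z^2$. For the totally anisotropic stored-momentum models of Crane, Ledger and Tóth, and for the anisotropic polymer, we prove the conjectured $t(\log t)^{2/3}$ law, with the exact constant and a central limit theorem.

## 1. Introduction

Amit, Parisi and Peliti [APP] predicted in 1983 that a planar walk repelled by its own local time is superdiffusive by a power of $\log t$. The power has been disputed even in the physics literature (see [HTV, CG]). Crane, Ledger and Tóth [CrLT] introduced their stored-momentum models as lattice versions of this problem. We determine the power for the four stationary models below.

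### 1.1 Models

Let $V$ be a real radial Schwartz function on $\mathbb R^2$ with $\hat V(p)=\int e^{ip\cdot x}V(x)\,dx\ge0$ and $\hat V(0)>0$. In each model $X_0=0$.

**(P) The self-repelling Brownian polymer** [DR, TV]. For $\nu>0$,
$$dX_t=\sqrt{2\nu}\,dB_t+\Big(\omega(X_t)-\int_0^t\nabla V(X_t-X_s)\,ds\Big)dt .$$
Here $\omega$ is the centred Gaussian gradient field whose covariance has Fourier transform $p_jp_l|p|^{-2}\hat V(p)$. After a time change, $1/\nu$ is the coupling constant.

**(W) The true self-avoiding walk, Gaussian case** [HTV]. The walk jumps from $x\in\mathbb Z^2$ to a neighbour $x'$ at rate $w(\ell_t(x)-\ell_t(x'))$. Here $\ell_t$ is $\ell_0$ plus the occupation time, and $\ell_0$ is the discrete Gaussian free field modulo constants, with energy $\frac12\sum_{\text{edges}}(\nabla\ell)^2$. The function $w$ is positive, continuous and of polynomial growth, and $w(u)-w(-u)=u$. An example is $w(u)=\log(1+e^u)$.

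**(AP) The anisotropic polymer** [TV]. This is
$$dX_t=\sqrt2\,dB_t+\Big(\omega(X_t)-\int_0^t\partial_1V(X_t-X_s)\,ds\Big)e_1\,dt,$$
where $\omega$ is a centred scalar Gaussian field with covariance $V$.

**(SM) The totally anisotropic stored-momentum models** [CrLT]. Each site of $\mathbb Z^2$, and the walker's hand, holds an independent uniform arrow $\pm e_1$. At rate 1 the walker steps along the arrow in its hand. In model $\mathrm{M1}_\varepsilon$ it then swaps the hand and site arrows. In model $\mathrm{M2}_\varepsilon$ it swaps them with probability $\frac12$ before the step, and again independently after it. In both models it also takes uniform nearest-neighbour steps at rate $\varepsilon>0$, with such fair swaps before and after.

In every case the environment $\eta_t$ seen from the particle is a stationary Markov process. We call its one-time law $\pi$. Expectations include the average over $\pi$, and $E(t)=\mathbb E|X_t|^2$.

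### 1.2 Previous results

For (P), Tóth and Valkó [TV] proved $t\log\log t\lesssim E(t)\lesssim t\log t$ in the sense of Laplace transforms, and conjectured $E(t)\asymp t\sqrt{\log t}$. To my knowledge these are still the best bounds at fixed coupling. Cannizzaro and Giles [CG] proved an invariance principle when the coupling tends to zero like $(\log t)^{-1/2}$. For (W), the same exponent is predicted in [HTV].

For (AP) and (SM), the known Laplace-transform bounds are $t\sqrt{\log t}$ and $t\log t$, and the conjectured order is $t(\log t)^{2/3}$ [TV, CrLT].

Analogous laws are known for other critical systems: diffusion in a static incompressible drift [CHT, CMOW, ABK], the stochastic Burgers equation [CMT], and asymmetric exclusion [Yau, Mo].

### 1.3 New results

Let $\zeta$ be an independent exponential time of rate $\lambda$. Define $\Sigma(k,\lambda)$ by
$$\mathbb E\,e^{ik\cdot X_\zeta}=\frac{\lambda}{\lambda+\Sigma(k,\lambda)} .$$
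A Brownian motion with generator $D\Delta$ has $\Sigma=D|k|^2$.

**Theorem 1.** *Consider (P), with any $\nu$ and $V$, or (W).*

*(a) There are $c,C>0$ such that, for all large $t$,*
$$c\,t\sqrt{\log t}\le \mathbb E|X_t|^2\le C\,t\sqrt{\log t}.$$

*(b) $\Sigma(k,\lambda)\asymp|k|^2\sqrt{\log(1/\lambda)}$, uniformly for $|k|^2\le\lambda\le\frac12$.*

*(c) For (P) there is $\nu_0=\nu_0(V)$ such that, uniformly for $\nu\ge\nu_0$ and $\nu|k|^2\le\lambda\le\nu$,*
$$\Sigma(k,\lambda)=\big(1+O(1/\nu)\big)\,|k|^2\Big(\nu^2+\frac{\hat V(0)}{4\pi}\log\frac\nu\lambda\Big)^{1/2}.$$

By (b), every limit point of $\lambda^{1/2}|\log\lambda|^{-1/4}X_\zeta$ has a square-integrable characteristic function, and hence a density. So the theorem gives the typical displacement as well as the second moment. Part (c) extends the square-root law of [CG] from the weak-coupling window to all time scales.

**Theorem 2.** *Put*
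$$\text{(SM):}\quad \alpha=\frac\varepsilon4,\quad d(t)=\Big(\frac{3\log t}{4\pi\sqrt\varepsilon}\Big)^{2/3};\qquad\quad \text{(AP):}\quad \alpha=1,\quad d(t)=\Big(\frac{3\hat V(0)\log t}{8\pi}\Big)^{2/3}.$$
*Then $\mathbb E|X_t|^2\sim2t\,d(t)$ as $t\to\infty$. Moreover*
$$s\mapsto\Big(\frac{X^1_{st}}{\sqrt{2t\,d(t)}},\ \frac{X^2_{st}}{\sqrt{2\alpha t}}\Big)$$
*converges in finite-dimensional distributions to standard planar Brownian motion.*

We do not obtain the exact constant or a central limit theorem in Theorem 1 at fixed coupling. The conjecture of [CrLT] for arrows that are not totally anisotropic also remains open.

### 1.4 Method

We use the resolvent method of [LQSY, Yau, TV], with an explicit approximate solution whose Fourier modes are ordered by scale. Scale-by-scale approximations with a running diffusivity appear in [CMOW, CMT], and I take that idea from there.

The obstacle for self-repelling models is resonance. A newly created mode can almost cancel the total momentum, which costs a full factor $\log t$. This is the "nuisance region" of [CG]; Tóth and Valkó handled it for test functions in the first chaos.

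The new ingredient is the kernel (7), in which the usual interaction term is replaced by a *finite difference of the running diffusivity*. Resonant terms then cancel in pairs in every chaos, and the error bound does not depend on the number of chaoses.

A comparison argument in the spirit of [Se] removes the small-coupling assumption. The passage from Gaussian variables to arrows in Section 5 is analogous to hard-core removal in [LQSY, Mo].

## 2. Generators

### 2.1 A stability lemma

Fix $k\ne0$. Let $L_k$ generate the contraction semigroup $\psi\mapsto\mathbb E_\eta[e^{ik\cdot X_t}\psi(\eta_t)]$ on $L^2(\pi)$. Let $\Pi_0$ be the projection onto constants, and put
$$\mathcal M=\lambda(1-\Pi_0)-L_k,\qquad [\psi]^2=\operatorname{Re}\langle\psi,\mathcal M\psi\rangle,\qquad \|z\|_*=\sup_{[\psi]\le1}|\langle\psi,z\rangle| .$$

Let $U=(\lambda-L_k)^{-1}\mathbf 1$. The number $\mathbb Ee^{ik\cdot X_\zeta}=\lambda\langle\mathbf 1,U\rangle$ is real by reflection symmetry. It is at least $\lambda^2\|U\|^2>0$, so $\Sigma=\Sigma(k,\lambda)$ is well defined. The function $f=(\lambda+\Sigma)U$ satisfies
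$$\Pi_0f=\mathbf 1,\qquad \mathcal Mf=\Sigma\mathbf 1,\qquad [f]^2=\Sigma. \tag{1}$$

**Lemma 1.** *If $\Pi_0F=\mathbf 1$ and $\mathcal MF=\Sigma_0\mathbf 1+z$ with $\Sigma_0>0$, then $[F-f]\le\|z\|_*$ and $|\sqrt\Sigma-\sqrt{\Sigma_0}|\le2\|z\|_*$.*

*Proof.* Since $F-f$ has mean zero, $[F-f]^2=\operatorname{Re}\langle F-f,z\rangle$. This gives the first bound. Also $|[F]^2-\Sigma_0|\le[F]\,\|z\|_*$, so $|[F]-\sqrt{\Sigma_0}|\le\|z\|_*$. Now use the triangle inequality for $[\cdot]$. ∎

### 2.2 Fock space

For the polymers, momenta lie in $\mathbb R^2$, and we set $m(dp)=(2\pi)^{-2}\hat V(p)\,dp$ and $y(p)=p$. For the lattice models they lie in the torus $[-\pi,\pi)^2$, and we set $m(dp)=(2\pi)^{-2}dp$ and $y_j(p)=2\sin(p_j/2)$.

From now on $|p|$ denotes the Euclidean norm of $y(p)$. On the torus this is the norm of $(e^{ip_j}-1)_j$, so it obeys the triangle inequality. In both settings $p\mapsto|p|$ has bounded gradient and Hessian $O(1/|p|)$.

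The measure $m$ is finite and has bounded density. In polar coordinates for $y$, with $r\le1$,
$$m(dp)=\frac b\pi\,(1+O(r))\,r\,dr\,d\theta, \tag{2}$$
where $b=\hat V(0)/4\pi$ for the polymers and $b=1/4\pi$ on the lattice.

Let $\mathcal F$ be the $L^2$ space of functions of finite sets $\sigma$ of momenta, with measure $d\sigma=\sum_n m^{\otimes n}/n!$. The vacuum $\mathbf 1$ is the indicator of $\emptyset$, and $N(\sigma)$ is the cardinality of $\sigma$. We repeatedly use the identity
$$\int\sum_{q\in\tau}\Phi(\tau\setminus q,q)\,d\tau=\iint\Phi(\sigma,q)\,m(dq)\,d\sigma. \tag{3}$$

The total momentum is $P(\sigma)=k+\sum_{p\in\sigma}p$. Functions of $P$ act by multiplication. For a real kernel $g(q,P)$, define the mutually adjoint operators
$$T_g\psi(\tau)=\sum_{q\in\tau}g(q,P(\tau\setminus q))\,\psi(\tau\setminus q),\qquad T_g^*\psi(\sigma)=\int g(q,P(\sigma))\,\psi(\sigma\cup q)\,m(dq).$$
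Write $T=T_g$, where for (P) and (W)
$$g(q,P)=\frac{|P+q|^2-|P|^2-|q|^2}{2|q|}. \tag{4}$$
For (AP) take $g=P_1$, and for (SM) take $g=\sin P_1$. In all cases $|g(q,P)|\le|P|$.

### 2.3 The Gaussian models

The Wiener chaos expansion identifies $L^2(\pi)$ with $\mathcal F$. We use the following first-chaos kernels:

- (P): $-ip_je^{ip\cdot x}/|p|$ for $\omega_j(x)$;
- (AP): $e^{ip\cdot x}$ for $\omega(x)$;
- (W): $(e^{ip\cdot x}-e^{ip\cdot x'})/|p|$ for $\eta(x)-\eta(x')$.

Let $\mathcal C$ consist of the $\psi$ with finitely many chaos components and $|P|^2\psi\in\mathcal F$. For (W) and a unit lattice vector $e$, put $\xi_e=\eta(0)-\eta(e)$ and $\nabla_e=e^{iP\cdot e}-1$. Let $\bar w$ be the even part of $w$. Then $\inf\bar w>0$, since $\bar w$ is continuous and $\bar w(u)>|u|/2$.

**Lemma 2.** *The space $\mathcal C$ lies in the domains of $L_k$ and $L_k^*$. On it, $L_k=-S+A$ and $L_k^*=-S-A$, where*

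| Model | $S$ | $A$ | $c_0$ |
|---|---|---|---|
| (P) | $\nu\lvert P\rvert^2$ | $T-T^*$ | $\nu$ |
| (W) | $\frac12\sum_e\nabla_e^*\bar w(\xi_e)\nabla_e$ | $T-T^*$ | $\inf\bar w$ |
| (AP) | $\lvert P\rvert^2$ | $i(T+T^*)$ | $1$ |

*Every $\psi$ in the domain of $L_k$ satisfies $-\operatorname{Re}\langle\psi,L_k\psi\rangle\ge c_0\||P|\psi\|^2$.*

*Proof. Polymers.* By [TV, §§1.3, 2.1], $\pi$ is stationary and the generator acts on polynomials as $\nu\Delta+\sum_j(a_j^*\nabla_j+\nabla_ja_j)$. Here $\omega_j(0)=a_j^*+a_j$ is the splitting into creation and annihilation parts. For (AP), $\nu=1$ and only $j=1$ occurs. By Itô's formula, the factor $e^{ik\cdot X_t}$ replaces $\nabla$ by $iP$. This gives the table.

On the $n$th chaos, $\|A\psi\|\le C\sqrt{n+1}\,\|(1+|P|)\psi\|$. So the formula extends to $\mathcal C$ by closure.

The remaining claims follow once $\mathcal C$ is known to be a core. Let $z\perp(1-L_k)\mathcal C$, with chaos components $z_n$. The bound on $A$ and duality give $\beta_n:=\|(1+S)^{1/2}z_n\|^2<\infty$. Testing against $z_0+\dots+z_n$ and using the antisymmetry of $A$,
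$$B_n:=\sum_{j\le n}\beta_j\le C\sqrt{(n+1)\beta_n}\,\|z_{n+1}\|.$$
Suppose $z\neq0$, and sum over those $n$ with $B_n>0$. Since $\sum\beta_n/B_n^2<\infty$, Cauchy–Schwarz gives $\sum(n+1)^{-1/2}<\infty$, a contradiction.

*The walk* (compare [HTV, §3]). The initial gradients grow at most logarithmically, so there is no explosion. Given $\ell_0$, a path on $[0,t]$ has density
$$\prod_{\text{jumps}}w\big(\ell_s(X_{s-})-\ell_s(X_s)\big)\cdot\exp\Big(-\int_0^t\sum_e\bar w(\xi_e(\eta_s))\,ds\Big)\cdot e^{-Z/2}.$$
Here $Z=\int_0^t\sum_e\xi_e(\eta_s)\,ds$ is the increase of the Gaussian energy.

The reversal $(\ell_s,X_s)\mapsto(-\ell_{t-s},X_{t-s})$ preserves the first two factors and changes the sign of $Z$. The Cameron–Martin factor for the shift from $\ell_0$ to $\ell_t$ is $e^{-Z}$. Hence the recentred reversal preserves the law. This proves stationarity and $L_k^*=(-1)^NL_k(-1)^N$.

On polynomials, $L_k=\sum_ew(\xi_e)\nabla_e+\partial/\partial\eta(0)$. Write $\xi_e=a_e^*+a_e$; then $\partial/\partial\eta(0)=\sum_ea_e$. The even part of $w$ gives $-S$. The rest is
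$$\tfrac12\sum_ea_e^*\nabla_e+\tfrac12\sum_ea_e(\nabla_e+2)=T-T^*,$$
because on the torus
$$|q|\,g(q,P)=\sum_j\big[\sin P_j\sin q_j-(1-\cos P_j)(1-\cos q_j)\big]. \tag{5}$$
These operators are bounded on each chaos, so the formula extends to $\mathcal C$.

Finally, by stationarity,
$$-2\operatorname{Re}\langle\psi,L_k\psi\rangle=\lim_{t\downarrow0}t^{-1}\mathbb E|e^{ik\cdot X_t}\psi(\eta_t)-\psi(\eta_0)|^2 .$$
Keep only paths with exactly one jump. Cameron–Martin shifts are continuous in probability, so Fatou's lemma bounds the limit below by $\sum_e\mathbb E[w(\xi_e)|\nabla_e\psi|^2]$. Pairing $e$ with $-e$ by translation replaces $w$ by $\bar w$, and the inequality follows. ∎

## 3. Functions supported on chains

Fix $\delta$ with $|k|\le\delta\le1$, and put $\langle P\rangle=\max(|P|,\delta)$. Define
$$W(\sigma)=|P(\sigma)|^2+\delta^2\,1_{\sigma\ne\emptyset},\qquad \|\psi\|_{\pm1}^2=\int W^{\pm1}|\psi|^2\,d\sigma .$$
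Throughout, we abbreviate
$$Q=P+q,\qquad Q'=P+q',\qquad R=P+q+q'.$$

Let $M\ge10$. Let $\kappa(P,q)$ be a bounded real kernel that vanishes unless $M\langle P\rangle\le|q|\le2$. Write $\varrho(\sigma)=\max_{p\in\sigma}|p|$, with $\varrho(\emptyset)=0$. Ignoring the null set of ties, define $u$ by
$$u(\emptyset)=1,\qquad u(\sigma\cup q)=\kappa(P(\sigma),q)\,u(\sigma)\quad\text{if }|q|>\varrho(\sigma).$$

Call $\sigma$ a *chain* if $u(\sigma)\ne0$. A nonempty chain has the following properties.

- Its total momentum satisfies $0.9\,\varrho(\sigma)\le|P(\sigma)|\le1.1\,\varrho(\sigma)$.
- The norms of its points lie in $[M\delta,2]$, and consecutive norms have ratio at least $0.9M\ge9$.

In particular a chain has $O(\log(2/\delta))$ points, so $u\in\mathcal C$. Also, $u(\sigma)\kappa(P(\sigma),q)\neq0$ forces $|q|>\varrho(\sigma)$. Hence, by (3),
$$\mu:=\int_{\sigma\ne\emptyset}|P|^2u^2\,d\sigma=\int u(\sigma)^2\int|Q|^2\kappa(P,q)^2\,m(dq)\,d\sigma. \tag{6}$$

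Given a real function $H$ of the momentum, define
$$\Gamma(P)=\int g(q,P)\kappa(P,q)\,m(dq),\qquad h(q,P)=g(q,P)-H(Q)\kappa(P,q),$$
$$\mathcal N(P,q,q')=g(q',Q)\,\kappa(P,q)+g(q,Q')\,\kappa(P,q'),$$
$$I_1(P)=\int\frac{h(q,P)^2\,m(dq)}{|q|\,(|q|+\langle P\rangle)},\qquad I_2(P)=\iint_{|R|\le|q|/10}\frac{\mathcal N(P,q,q')^2}{\delta^2+|R|^2}\,m(dq)\,m(dq').$$

**Lemma 3.** *We have $(T^*-T)u=(\Gamma-H\,1_{\sigma\neq\emptyset})u+z$, where*
$$\|z\|_{-1}^2\le CM^{-2}\mu+C\int(I_1+I_2)(P(\sigma))\,u(\sigma)^2\,d\sigma .$$
*The constant $C$ depends only on $m$.*

*Proof.* By the definition of $u$, we have $Tu=H1_{\sigma\ne\emptyset}u+T_hu$ and $T^*u=\Gamma u+Y$, where
$$Y(\sigma)=\int_{|q|<\varrho(\sigma)}g(q,P(\sigma))\,u(\sigma\cup q)\,m(dq).$$
So $z=Y-T_hu$.

*Step 1: the term $Y$.* Only $|q|\le2\varrho(\sigma)/M$ contributes. Use $|g|\le|P|$ and Cauchy–Schwarz with weight $|q|$:
$$\frac{Y(\sigma)^2}{W(\sigma)}\le C\,\frac{\varrho(\sigma)}M\int_{|q|<\varrho(\sigma)}|q|\,u(\sigma\cup q)^2\,m(dq).$$
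In a chain $\tau$, the norms of all points but the largest sum to at most $C\varrho(\tau)/M$. So (3) gives $\|Y\|_{-1}^2\le CM^{-2}\mu$.

*Step 2: non-resonant sets.* Call $\tau$ *resonant* if $N(\tau)\ge2$ and $|P(\tau)|<\varrho(\tau)/20$. Suppose that $\tau$ is not resonant and that $\sigma=\tau\setminus q$ is a chain. Then
$$\frac{\sum_{p\in\tau}|p|}{W(\tau)}\le\frac C{|q|+\langle P(\sigma)\rangle}.$$
Indeed, if $\sigma\ne\emptyset$, the numerator is at most $3\varrho(\tau)$, the denominator is at least $\varrho(\tau)^2/400$, and $\varrho(\tau)\asymp|q|+\langle P(\sigma)\rangle$. If $\sigma=\emptyset$, use $\delta^2+|k+q|^2\ge c(|q|+\delta)^2$.

By Cauchy–Schwarz,
$$(T_hu)(\tau)^2\le\Big(\sum_{p\in\tau}|p|\Big)\sum_{q\in\tau}\frac{h(q,P(\tau\setminus q))^2\,u(\tau\setminus q)^2}{|q|}.$$
By (3), non-resonant sets therefore contribute at most $C\int I_1u^2$ to $\|T_hu\|_{-1}^2$.

*Step 3: resonant sets.* A resonant $\tau$ is not a chain, so $T_hu(\tau)=Tu(\tau)$. Suppose $\tau\setminus q'$ is a chain with largest point $q$ and total momentum $Q$. Then
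$$0.9|q|\le|Q|\le1.1|q|,\qquad \big||q'|-|Q|\big|<\tfrac1{20}\max(|q|,|q'|).$$
Hence $0.85|q|\le|q'|\le1.2|q|$, while all other points have norm at most $|q|/9$.

So only the two largest points of $\tau$ can contribute to the sum defining $Tu(\tau)$. Call them $q,q'$, and let $\sigma$ be the rest. Then
$$Tu(\tau)=u(\sigma)\,\mathcal N(P(\sigma),q,q'),$$
and if this is nonzero then $|R|\le\min(|q|,|q'|)/10$. Applying (3) twice bounds the resonant contribution by $\int I_2u^2$. ∎

## 4. Proof of Theorem 1

Here $g$ is given by (4).

### 4.1 The approximate solution

In this subsection $\nu\ge1$ is a free parameter, and constants depend only on $m$. Define the running diffusivity
$$D(r)=\Big(\nu^2+2b\int_{r\wedge1}^1\frac{1-x}x\,dx\Big)^{1/2},\qquad\text{so that}\qquad D'(r)=-\frac{b\,(1-r)_+}{rD(r)} .$$
The derivative is locally Lipschitz, with $|D''(r)|\le C/(r^2D(r))$. Also $D(r)\asymp D(r')$ when $r\asymp r'$. We write $D(p)$ for $D(|p|)$.

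**Proposition 4.** *There is $\nu_0\ge1$ with the following property. Let $\nu\ge\nu_0$ and $0<|k|\le\delta\le1$, and put $\Sigma_0=D(\delta)|k|^2$. Then there is a real $u\in\mathcal C$ with $u(\emptyset)=1$ such that*
$$(\nu W-T+T^*)u=\Sigma_0\mathbf 1+\mathsf r,\qquad \|u\|_1^2+\|\mathsf r\|_{-1}^2\le C\,\Sigma_0/\nu .$$

*Proof.* Let $\chi$ equal $0$ on $[0,10]$, equal $1$ on $[20,\infty)$, and be linear in between. Apply Section 3 with $M=10$ and
$$\kappa(P,q)=\frac{D(q)-D(Q)}{b\,|Q|}\;\chi\Big(\frac{|q|\wedge|Q|}{\langle P\rangle}\Big),\qquad H(Q)=\nu\delta^2+D(Q)|Q|^2. \tag{7}$$
Since $D$ is constant on $[1,\infty)$, this kernel vanishes unless $10\langle P\rangle\le|q|\le2$.

*Step 1: one-mode integrals.* Put $\vartheta=\min\big(1,\ |q|+\langle P\rangle/|q|\big)$. From (4), $g(q,P)=|Q|-|q|+O(|P|^2/|q|)$. For $|q|\ge10\langle P\rangle$, Taylor's formula gives
$$D(q)-D(Q)=\frac b{|Q|D(Q)}\Big[(1-|Q|)_+\,(|Q|-|q|)+O(|P|^2/|q|)\Big].$$
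Where the cutoff in (7) differs from 1, we have $\vartheta\ge c$. Hence, for all $q$,
$$D(Q)|Q|^2\kappa(P,q)=g(q,P)+O(|P|\vartheta). \tag{8}$$
On the support of $\kappa$, also $\nu\delta^2|\kappa|\le C|P|\delta^2/|q|^2\le C|P|\vartheta$. Thus $|h|\le C|P|\vartheta$, and
$$I_1(P)\le C|P|^2\Big[\int_{|q|\le\langle P\rangle}\frac{m(dq)}{|q|\langle P\rangle}+\int_{|q|>\langle P\rangle}\Big(1+\frac{\langle P\rangle^2}{|q|^4}\Big)m(dq)\Big]\le C|P|^2. \tag{9}$$

On the annulus $10\langle P\rangle\le|q|\le2$, (8) gives
$$\kappa=\frac{g+O(|P|\vartheta)}{D(q)|q|^2},$$
and the integral of $\vartheta/|q|^2$ over this annulus is bounded. There, by (4) in the plane and (5) on the torus, $g=|P|(\cos\theta+O(|q|))$, where $\theta$ is the angle between $y(P)$ and $y(q)$. Integrating with (2),
$$\Gamma(P)=|P|^2\Big(\int_{\langle P\rangle\wedge1}^1\frac{b\,dr}{rD(r)}+O(1)\Big)=|P|^2\big(D(\langle P\rangle)-\nu+O(1)\big). \tag{10}$$
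In the same way,
$$\int|Q|^2\kappa^2\,m(dq)=|P|^2\big(K(P)+O(1)\big),\qquad K(P):=\int_{\langle P\rangle\wedge1}^1\frac{b\,dr}{rD(r)^2}. \tag{11}$$

*Step 2: the resonant cancellation.* Let $|R|\le|q|/10$, and note that
$$q'=-(q+P-R),\qquad Q'=-(q-R).$$
If $\mathcal N\ne0$, then $9\langle P\rangle\le|q|\le3$. In that case every point $q+xP-x'R$ with $x,x'\in[0,1]$ has norm comparable to $|q|$.

By (4),
$$g(q',Q)=-|Q|+\frac{|R|^2-(|Q|-|q'|)^2}{2|q'|}=-|Q|\big(1+O(|R|^2/|q|^2)\big).$$
Likewise $g(q,Q')=-|Q'|(1+O(|R|^2/|q|^2))$. These factors cancel the denominators in (7).

The arguments of the cutoffs in $\kappa(P,q)$ and $\kappa(P,q')$ differ by at most $|R|/\langle P\rangle$. Both cutoffs equal 1 unless $|q|\le C\langle P\rangle$. So they differ by $O(|R|/|q|)$. Each of $D(q)-D(Q)$ and $D(q')-D(Q')$ is $O(|P|/(|q|D(q)))$. Therefore
$$b\,|\mathcal N|\le\big|D(q)-D(q+P)+D(q+P-R)-D(q-R)\big|+C\,\frac{|P|\,|R|}{|q|^2D(q)} .$$
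The first term is a mixed second difference of $p\mapsto D(|p|)$, whose Hessian is $O(1/(|p|^2D(p)))$. Hence
$$|\mathcal N(P,q,q')|\le C\,\frac{|P|\,|R|}{|q|^2D(q)}.$$

The factor $|R|$ removes the singularity in $I_2$. Integrating over $|R|\le|q|/10$ and then using (11),
$$I_2(P)\le C|P|^2\big(K(P)+1\big)\le C|P|^2+C\int|Q|^2\kappa^2\,m(dq). \tag{12}$$

*Step 3: closing the estimate.* By Lemma 3, (6), (9) and (12), $\|z\|_{-1}\le C\|u\|_1$.

On nonempty chains $\langle P\rangle=|P|$, so (10) gives $\nu W+\Gamma-H=O(|P|^2)$. At the empty set it gives $\nu W+\Gamma=\Sigma_0+O(|k|^2)$. So the stated equation holds with
$$\|\mathsf r\|_{-1}\le C_0\|u\|_1,$$
where $C_0$ does not depend on $\nu$, $\delta$ or $k$.

Pair the equation with $u$. Since $T-T^*$ is antisymmetric,
$$\nu\|u\|_1^2=\Sigma_0+\langle u,\mathsf r\rangle\le\Sigma_0+C_0\|u\|_1^2 .$$
For $\nu\ge\nu_0:=\max(1,2C_0)$ this gives $\|u\|_1^2\le2\Sigma_0/\nu$. ∎

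### 4.2 Part (c)

Take $\delta^2=\lambda/\nu$. By Lemma 2, $\mathcal M=\nu W-T+T^*$ on $\mathcal C$, and $[\psi]\ge\sqrt\nu\,\|\psi\|_1$. Hence $\|\mathsf r\|_*\le C\sqrt{\Sigma_0}/\nu$. Apply Lemma 1, and note that $D(\delta)^2=\nu^2+b\log(\nu/\lambda)+O(1)$.

### 4.3 Part (b)

Apply Proposition 4 with the parameter $\nu_0$ and $\delta=\sqrt\lambda$, whatever the coupling of the model. Then $\Sigma_0\asymp|k|^2\sqrt{\log(1/\lambda)}$.

Put $\mathcal S=\lambda(1-\Pi_0)+S$. Lemma 2 and Cauchy–Schwarz for the form $[\cdot]^2$ give
$$\|f\|_1\le C[f],\qquad |\langle f,\mathcal S\psi\rangle|\le[f]\,[\psi]\quad(\psi\in\mathcal C). \tag{13}$$
Split $u=u_++u_-$ and $\mathsf r=\mathsf r_++\mathsf r_-$ into even and odd chaoses. We claim that
$$[u_\pm]\le C\|u\|_1. \tag{14}$$

For (P) this is immediate. For (W), call a set *sparse* if its norms are at most 2 and consecutive norms have ratio at least 9. Subsets of sparse sets are sparse. If $\psi$ is supported on sparse sets, then so is $a_e\psi$. Moreover, Cauchy–Schwarz with weight $|q|$ and (3) give
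$$\|a_e\psi\|^2\le C\int\sum_{q\in\tau}|q|\,|\psi(\tau)|^2\,d\tau\le C\|\psi\|^2 .$$
Each power of $\xi_e$ is a finite combination of operators $(a_e^*)^ia_e^j$. Since $\bar w$ grows polynomially, it follows that $\mathbb E[\bar w(\xi_e)|\psi|^2]\le C\|\psi\|^2$. Taking $\psi=\nabla_eu_\pm$ proves (14).

The operator $A$ reverses parity, so the equation of Proposition 4 splits into
$$Au_+=\nu_0Wu_--\mathsf r_-,\qquad Au_-=\nu_0Wu_+-\mathsf r_+-\Sigma_0\mathbf 1 .$$
Pair $\mathcal Mf=\Sigma\mathbf 1$ with $u_+$ and with $u_-$, using $\mathcal M^*=\mathcal S+A$ on $\mathcal C$. We obtain
$$\Sigma=\langle f,\ \mathcal Su_++\nu_0Wu_--\mathsf r_-\rangle,\qquad \Sigma_0=\langle f,\ \mathcal Su_-+\nu_0Wu_+-\mathsf r_+\rangle .$$
By (1), (13), (14) and Proposition 4, each right side is at most $C\sqrt{\Sigma\,\Sigma_0}$. Thus $\Sigma\asymp\Sigma_0$.

### 4.4 Part (a)

Letting $k\to0$ in the characteristic function gives
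$$\mathbb E(X^j_\zeta)^2=\frac2\lambda\lim_{x\to0}\frac{\Sigma(xe_j,\lambda)}{x^2}. \tag{15}$$
So $\mathbb E|X_\zeta|^2\asymp\lambda^{-1}\sqrt{\log(1/\lambda)}$.

Since $X$ has stationary increments,
$$\big|\sqrt{E(t+s)}-\sqrt{E(t)}\big|\le\sqrt{E(s)} . \tag{16}$$
Average the resulting bound $E(t)\le2E(s)+2E(t-s)$ over $s\in[0,t]$. This gives $E(t)\le4e\,\mathbb E|X_\zeta|^2$ with $\lambda=1/t$. By (16), $E$ is also locally bounded. Hence, for large $t$,
$$\sup_{s\le t}E(s)\le C_1\,t\sqrt{\log t}.$$

For the lower bound, write an arbitrary $s>0$ as a multiple of $t$ plus a remainder. Then (16) gives
$$E(s)\le2(s/t)^2E(t)+2C_1t\sqrt{\log t}.$$
Average over $s=\zeta$ with $\lambda=1/(Bt)$, where $B\ge1$:
$$c\,Bt\sqrt{\log t}\le4B^2E(t)+2C_1t\sqrt{\log t}.$$
Fixing $B\ge4C_1/c$ completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Let $\lambda$ be small and $0<|k|\le\delta=\sqrt\lambda$. Put
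$$\Lambda=\log(1/\lambda),\qquad M=\Lambda^3,\qquad \Xi=|k_1|\,\Lambda^{1/6}\log\Lambda+|k|^2 .$$
Now $g=g(P)$ is odd, with $|g|\le|y_1|$ and $g=y_1(1+O(|P|^2))$.

### 5.1 The approximate solution

Redefine $D(r)=\big(3b\,\alpha^{-1/2}\log(1/r)\big)^{2/3}$, so that $D(\delta)=d(1/\lambda)$. Apply Section 3 with
$$H(Q)=\lambda+D(|Q|)\,y_1(Q)^2+\alpha\,y_2(Q)^2,$$
$$\kappa(P,q)=\frac{g(P)\,\chi_P(Q)}{H(Q)},\qquad \chi_P(Q)=\chi\Big(\frac{|Q|}{M\langle P\rangle}\Big)\chi\Big(\frac1{M|Q|}\Big).$$
On the support of $\chi_P$ we have $1\le D\le\Lambda$ and $H(Q)\ge c|Q|^2$. Every subset of a chain has $|P|\le1/M$.

Write $s=\log(1/|Q|)$. The two angular integrals we need are
$$\frac b\pi\int_0^{2\pi}\frac{d\theta}{D\cos^2\theta+\alpha\sin^2\theta}=\frac{2b}{\sqrt{\alpha D}}=\frac{dD}{ds},\qquad \frac b\pi\int_0^{2\pi}\frac{\cos^2\theta\,d\theta}{(D\cos^2\theta+\alpha\sin^2\theta)^2}=\frac1{3s}. \tag{17}$$

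Use the first integral to compute $\Gamma$. The cutoffs remove two $s$-intervals of length $O(\log\Lambda)$. The term $\lambda$ in $H$ and the error in (2) contribute $O(1)$. So, for $\langle P\rangle\le1/M$,
$$\Gamma(P)=y_1(P)^2\big(D(\langle P\rangle)+O(\log\Lambda)\big). \tag{18}$$

Let $Q^{(1)},\dots,Q^{(n)}$ be the successive total momenta along a chain. Their norms increase within $[\delta,1/M]$, and
$$y_1(P)^2u^2\le k_1^2\prod_{j=1}^n\frac{y_1(Q^{(j)})^2}{H(Q^{(j)})^2}.$$
Integrate, sum over $n$, and use the second integral in (17):
$$\mu_1:=\|y_1u\|^2\le k_1^2\exp\Big(\int_1^\Lambda\frac{ds}{3s}+C\Big)\le Ck_1^2\Lambda^{1/3}. \tag{19}$$
By (6), $\mu\le C\Lambda\mu_1$.

Next, $h=g(P)(1-\chi_P(Q))$ vanishes for $21M\langle P\rangle\le|q|\le1/(21M)$. Hence $I_1\le Cy_1^2\log\Lambda$.

For $I_2$, write
$$\mathcal N=g(P)\big(\phi(Q)+\phi(Q')\big),\qquad \phi=g\chi_P/H .$$
The function $\phi$ is odd, $|\nabla\phi(Q)|\le C\Lambda/|Q|^2$, and $\int\phi^2\,dm\le C\log\Lambda$ by (17). Where the integrand of $I_2$ is nonzero, $|Q|\asymp|Q'|\asymp|q|$ and $M\langle P\rangle\le|q|\le1$. There are two regions.

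- If $|R|\ge|q|/M$, bound the two terms of $\mathcal N$ separately. This region contributes at most $Cy_1^2\log M\int\phi^2\,dm$.
- If $|R|<|q|/M$, then $|Q+Q'|=|R+P|\le2|q|/M$. By oddness, $|\phi(Q)+\phi(Q')|\le C\Lambda/(M|q|)$. This region contributes at most $Cy_1^2\Lambda^4/M^2$.

Thus $I_2\le Cy_1^2\log^2\Lambda$. Lemma 3, (18) and (19) now give
$$(\lambda1_{\sigma\ne\emptyset}+\alpha y_2^2-T+T^*)u=\Sigma_0\mathbf 1+\mathsf r,\qquad\|\mathsf r\|_{-1}\le C\,\Xi,$$
where $\Sigma_0=d(1/\lambda)\,y_1(k)^2+\alpha\,y_2(k)^2$. In terms of $v=i^Nu$, this reads
$$(\lambda1_{\sigma\ne\emptyset}+\alpha y_2^2-iT-iT^*)v=\Sigma_0\mathbf 1+i^N\mathsf r. \tag{20}$$
Also $\|v-\mathbf 1\|^2\le\mu/(M\delta)^2\to0$ as $\lambda\to0$.

**Proposition 5.** *For (AP) and (SM) there is a function $F$ of mean 1 with $\|\mathcal MF-\Sigma_0\mathbf 1\|_*\le C\,\Xi$. Moreover $\|F-\mathbf 1\|\to0$ as $\lambda\to0$, uniformly in $|k|\le\sqrt\lambda$.*

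For (AP), take $F=v$. By Lemma 2, $\mathcal Mv$ differs from the left side of (20) by $y_1^2v$, and $\|y_1^2v\|_{-1}^2\le\mu_1$.

### 5.2 Proof of Proposition 5 for (SM)

*The generator.* Let $\omega_x,\omega_\star\in\{\pm1\}$ be the site and hand arrows. Let $e^{iP_j}$ denote $e^{ik_j}$ times the shift of the site arrows by $e_j$. These unitaries commute with each other and with multiplication by $\omega_\star$.

Let $\mathsf s$ exchange $\omega_0$ and $\omega_\star$, and put $\Pi=(1+\mathsf s)/2$. A step along the hand arrow is the unitary
$$\Theta=e^{i\omega_\star P_1}=1-\tfrac12y_1^2+i\omega_\star g(P).$$
Then
$$L_k=G+\varepsilon\big(\Pi(1-\tfrac14|P|^2)\Pi-1\big),$$
where $G=\Theta\mathsf s-1$ for $\mathrm{M1}_\varepsilon$ and $G=\Pi\Theta\Pi-1$ for $\mathrm{M2}_\varepsilon$. Since $G+1$ is a contraction and $|P|$ is bounded,
$$[\psi]^2\ge c\big(\lambda\|(1-\Pi_0)\psi\|^2+\||P|\psi\|^2+\|(1-\Pi)\psi\|^2\big). \tag{21}$$

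*From Fock space to arrows.* For $\psi\in\mathcal F$, define
$$\check\psi(x_1,\dots,x_n)=\int\psi(\{p^1,\dots,p^n\})\,e^{-i\sum_j p^j\cdot x_j}\,dm^{\otimes n},\qquad \iota\psi=\sum_{B\subset\mathbb Z^2\text{ finite}}\check\psi(B)\prod_{x\in B}\omega_x .$$
By Plancherel, $\iota$ is a contraction. It commutes with functions of $P$ and with $\Pi_0$. Therefore (21) gives:

1. $\|\iota\psi\|_*\le C\|\psi\|_{-1}$;
2. $\|\omega_\star\iota\psi\|_*\le C\|(\lambda+|P|^2)^{-1/2}\psi\|$;
3. $\|y_1z\|_*\le C\|z\|$;
4. $\|z\|_*\le C\|z\|$ whenever $\Pi z=0$.

Let $a^*=T_1$ and $a=T_1^*$ be the operators with constant kernel 1, so that $T=a^*g$ and $T^*=ga$. In position space, $a$ sets one argument equal to $0$. Define
$$F=\iota v+\omega_\star\,\iota av .$$
This has mean 1. For $0\notin B$, the monomials $\omega_0\prod_B\omega_x$ and $\omega_\star\prod_B\omega_x$ have the same coefficient $\check v(B\cup0)$. Hence $\mathsf sF=F$.

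Cauchy–Schwarz with weight $|q|^2$, together with (3) and the bound $|P|\le1/M$, gives
$$\|av\|^2\le C\Lambda\mu,\qquad \|(\lambda+|P|^2)^{1/2}av\|^2+\|a(gv)\|^2\le C\Lambda M^{-2}\mu\le C\Lambda^{-4}\mu_1. \tag{22}$$
Also $\||P|^2v\|^2\le|k|^4+M^{-2}\mu$. Consequently $\|F-\mathbf 1\|\to0$ and
$$\|y_1F\|+\||P|^2F\|\le C\,\Xi. \tag{23}$$

*The error terms.* Write $\equiv$ for equality up to terms whose $\|\cdot\|_*$ norm is $O(\Xi)$.

Since $\mathsf sF=F$, in both models $L_kF$ differs from $(\Theta-1-\alpha|P|^2)F$ by an element of $\ker\Pi$. That element has norm at most $\|y_1F\|+\alpha\||P|^2F\|$. By items 3 and 4 and (23),
$$\mathcal MF\equiv\lambda(F-\mathbf 1)+\alpha y_2^2F-i\omega_\star gF .$$
By item 2 and (22), $(\lambda+\alpha y_2^2)\,\omega_\star\iota av\equiv0$. Since $\omega_\star^2=1$, this leaves
$$\mathcal MF\equiv\iota\big(\lambda1_{\sigma\ne\emptyset}+\alpha y_2^2-iT^*\big)v-i\omega_\star\iota(gv).$$

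Write $\iota(gv)=F'+\omega_0F''$, with $F'$ and $F''$ independent of $\omega_0$. Then $\omega_0F'=\iota Tv$ and $\omega_0F''=\iota a^*a(gv)$. So
$$\omega_\star\iota(gv)=\iota Tv+(\omega_\star-\omega_0)F'+\omega_\star\iota a^*a(gv).$$
The middle term lies in $\ker\Pi$ and has norm at most $2\sqrt{\mu_1}$, so it is $\equiv0$ by item 4.

For the last term, recall that chains have $O(\Lambda)$ points and that $\int(\lambda+|q|^2)^{-1}dm\le C\Lambda$. Cauchy–Schwarz, (3) and (22) give
$$\|(\lambda+|P|^2)^{-1/2}a^*a(gv)\|^2\le C\Lambda^2\|a(gv)\|^2\le C\mu_1 .$$
So this term is $\equiv0$ by item 2.

Thus $\mathcal MF$ is equivalent to $\iota$ applied to the left side of (20). By item 1, $\mathcal MF\equiv\Sigma_0\mathbf 1$. ∎

### 5.3 Conclusion

Lemma 1 and Proposition 5 give
$$|\sqrt\Sigma-\sqrt{\Sigma_0}|+\sqrt\lambda\,\|f-F\|\le C\,\Xi. \tag{24}$$

*Mean square displacement.* Put $E_1(t)=\mathbb E(X_t^1)^2$. By (15) and (24),
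$$\int_0^\infty e^{-\lambda t}E_1(t)\,dt\sim2\lambda^{-2}d(1/\lambda).$$
Karamata's Tauberian theorem gives $\int_0^tE_1\sim t^2d(t)$.

As in §4.4, $E_1$ satisfies (16), and $\sup_{s\le t}E_1(s)\le Ct\,d(t)$ for large $t$. So, for fixed $\gamma\in(0,1)$ and large $t$, the function $\sqrt{E_1}$ varies by at most $C\sqrt{\gamma t\,d(t)}$ on $[t,(1+\gamma)t]$. The average of $E_1$ over this interval is asymptotic to $(2+\gamma)t\,d(t)$. Letting $\gamma\downarrow0$ gives $E_1(t)\sim2t\,d(t)$. The second coordinate has variance exactly $2\alpha t$, which is of lower order.

*Central limit theorem.* Fix $z\in\mathbb R^2\setminus\{0\}$, and take
$$k=\Big(\frac{z_1}{\sqrt{2t\,d(t)}},\ \frac{z_2}{\sqrt{2\alpha t}}\Big),\qquad\lambda=\frac Bt .$$
Here $B$ is fixed and large enough that $|k|\le\sqrt\lambda$. As $t\to\infty$ we have $\sqrt t\,\Xi\to0$. So (24) gives $t\Sigma\to|z|^2/2$ and $\|f-\mathbf 1\|\to0$.

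By (1), $(L_k+\Sigma)f=(\lambda+\Sigma)(f-\mathbf 1)$. Duhamel's formula then gives, for fixed $s\ge0$,
$$\|e^{stL_k}f-e^{-st\Sigma}f\|\le st\,(\lambda+\Sigma)\,\|f-\mathbf 1\|\to0 .$$
Hence $\mathbb E_\eta\,e^{ik\cdot X_{st}}\to e^{-s|z|^2/2}$ in $L^2(\pi)$. Apply this to successive increments, starting with the last, using the Markov property and stationarity. The joint characteristic functions converge to those of Brownian increments. This proves Theorem 2. ∎
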